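\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\GNP}{GNP}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Cp}{{\mathbb C}_p}

\begin{document}

\title[On the Newton polygons of exponential sums]{On the Newton polygons of exponential sums with distinct critical values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that if a convenient nondegenerate polynomial or Laurent polynomial over a finite field of characteristic $p$ has distinct critical values, then the Newton polygon of its $L$-function lies within $C/p$ of the Hodge polygon, where $C$ depends only on the Newton polytope.  This proves Wan's two conjectures on limits of Newton polygons for convenient polytopes of every dimension.
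\end{abstract}
\maketitle

\section{Introduction}

The $p$-adic size of exponential sums has been studied ever since Stickelberger factored Gauss sums.  For a Laurent polynomial $f$ in $n$ variables over a finite field, this information is recorded by the Newton polygon of the associated $L$-function.  Adolphson and Sperber \cite{AS} proved that when $f$ is nondegenerate, the Newton polygon lies on or above a Hodge polygon, which depends only on the Newton polytope $\Delta$ of $f$.  Wan \cite{W1} showed that a generic $f$ attains this bound when $p$ is congruent to $1$ modulo a certain integer depending on $\Delta$.  For other primes the bound is usually not attained.

Wan later conjectured that, for polytopes with enough lattice points, the discrepancy disappears as $p$ grows \cite[Conjectures 1.11 and 1.12]{W2}.  His first conjecture is that the generic Newton polygon in characteristic $p$ tends to the Hodge polygon.  The second and stronger one is that the same holds for the reductions of a single $f$ defined in characteristic zero, provided $f$ lies in a suitable Zariski dense open set.

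In one variable these conjectures were proved by Zhu \cite{Z1,Z2} for polynomials and by Li and Zhu \cite{LZ} for Laurent polynomials; see also Blache and F\'erard \cite{BF}.  In several variables, Blache \cite{B} obtained results for free sums of polytopes.  Zhu \cite{Z3} treated polytopes whose facets away from the origin are simplices, for families in which the terms on those facets are prescribed.  Recently Ren \cite{R} has studied the asymptotic behavior of the low slopes.  In higher dimension one meets a difficulty that is absent in one variable.  The leading terms of $f$ define varieties of positive dimension, and these may fail to be ordinary for infinitely many $p$.  One therefore cannot expect the reductions of a fixed $f$ to have the generic Newton polygon (see Example~1).

In this article we prove both conjectures when $\Delta$ is convenient.  This covers polynomials of any degree in any number of variables, as well as every polytope that has the origin in its interior and whose lattice points generate ${\mathbb Z}^n$.  The required condition on $f$ is explicit: its critical values should be distinct.  Furthermore, the estimate is uniform over all such $f$ and all finite fields (Theorem~\ref{main}).  We do not treat other positions of the origin, for which the second conjecture can fail (Example~4).

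We do not compute any Hasse polynomials.  Instead we replace $f$ by $zf$ and observe that the relevant minor of the Frobenius matrix satisfies, modulo $p$ and a high power of $z$, a differential equation that is independent of $p$.  The idea of bounding the order of vanishing of a Hasse invariant by means of a differential equation goes back to Igusa \cite{I}.  The main point here is to prove that the minor is not the zero solution.  For this we show that a certain subconnection of an exterior power of the Gauss--Manin connection is preserved by Frobenius.  We use the exponential torus of the differential Galois group, as in Katz \cite{Ka}, and a $p$-adic analysis at the irregular singular point, of the kind made by Dwork \cite{D2} and Crew \cite{C} for Kloosterman sums.

\section{Results}

Let $\Delta\subseteq{\mathbb R}^n$ be an $n$-dimensional polytope with vertices in ${\mathbb Z}^n$ and let ${\mathbb N}$ denote the nonnegative integers.  We call $\Delta$ {\it convenient\/} in either of the following cases.
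\begin{itemize}
\item[(T)] The origin is an interior point of $\Delta$.  We put $X={\mathbb G}_m^n$ and $M={\mathbb Z}^n$.
\item[(A)] $\Delta$ lies in ${\mathbb R}_{\geq0}^n$ and contains the origin and the unit vectors.  We put $X={\mathbb A}^n$ and $M={\mathbb N}^n$.
\end{itemize}
Except in Example~4, $\Delta$ is assumed to be convenient.  The {\it weight\/} of $u\in M$ is $w(u)=\min\{t\geq0\mid u\in t\Delta\}$.  Fix a positive integer $D$ with $w(M)\subseteq D^{-1}{\mathbb N}$.  Let $\zeta(u)$ be $0$ in case (T) and the number of zero coordinates of $u$ in case (A).  There are rational numbers $0\leq w_1\leq\dots\leq w_N$ such that
\begin{equation}\label{poincare}
\sum_{u\in M}t^{w(u)}(1-t)^{n-\zeta(u)}(-t)^{\zeta(u)}=\sum_{i=1}^N t^{w_i}
\end{equation}
(see Section~3).  The {\it Hodge polygon\/} $\HP(\Delta)$ is the polygon through the points $(k,w_1+\dots+w_k)$, $k=0,\dots,N$.  We regard polygons as functions on $[0,N]$.

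Let $f=\sum_u\lambda_ux^u$ have coefficients in a field, and suppose that $\Delta$ is the convex hull of the origin and the support of $f$.  One says that $f$ is {\it nondegenerate\/} if, for every face $\tau$ of $\Delta$ not containing the origin, $\sum_{u\in\tau}\lambda_ux^u$ has no critical point on ${\mathbb G}_m^n$.  In that case $f$ has $N$ critical points on $X$, counted with multiplicity \cite{Ko}.  Critical points and critical values are always taken over an algebraic closure.

Suppose that $f$ is nondegenerate and defined over ${\mathbb F}_q$, $q=p^a$.  Fix a nontrivial additive character $\chi$ of ${\mathbb F}_p$ and put
\[ L(X,f,T)=\exp\bigg(\sum_{m=1}^\infty\frac{T^m}{m}\sum_{x\in X({\mathbb F}_{q^m})}\chi\big(\Tr_{{\mathbb F}_{q^m}/{\mathbb F}_p}f(x)\big)\bigg). \]
By \cite{AS}, $L(X,f,T)^{(-1)^{n-1}}=\sum_{k=0}^Nb_kT^k$ is a polynomial of degree $N$.  We normalize the $p$-adic valuation by $\ord p=1$.  The {\it Newton polygon\/} $\NP(f)$ is the lower convex hull of the points $(k,a^{-1}\ord b_k)$.  It is independent of $\chi$ and is unchanged when ${\mathbb F}_q$ is enlarged.  By \cite[Section 3]{AS} (see also \cite{W2}),
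\begin{equation}\label{ASbound}
\NP(f)\geq\HP(\Delta),\quad\text{with equality at $0$ and at $N$.}
\end{equation}
Our main result is a bound in the other direction.

\begin{theorem}\label{main}
Let $\Delta$ be convenient.  There is a constant $C$, depending only on $\Delta$, with the following property.  If $f$ is nondegenerate with polytope $\Delta$ over a finite field of characteristic $p$ and has $N$ distinct critical values on $X$, then
\begin{equation}\label{bound}
\NP(f)\leq\HP(\Delta)+C/p.
\end{equation}
\end{theorem}

Let $\Sigma\subseteq\Delta\cap{\mathbb Z}^n$ contain the nonzero vertices of $\Delta$, and identify ${\mathbb A}^\Sigma$ with the space of Laurent polynomials supported in $\Sigma$.  The {\it generic Newton polygon\/} $\GNP(\Sigma,p)$ is the infimum of $\NP(f)$ over the nondegenerate $f\in{\mathbb A}^\Sigma(\overline{\mathbb F}_p)$.  Wan's conjectures concern the case $\Sigma=\Delta\cap{\mathbb Z}^n$ of the next statement.

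\begin{corollary}\label{wan}
In case {\rm (T)} assume that $\Sigma$ generates the group ${\mathbb Z}^n$, and in case {\rm (A)} assume that $\Sigma$ contains the unit vectors.

{\rm (a)} There is a Zariski dense open set ${\mathcal U}\subseteq{\mathbb A}^\Sigma$, defined over ${\mathbb Q}$, such that for every $f\in{\mathcal U}(\overline{\mathbb Q})$
\[ \NP(f\bmod{\mathfrak p})=\HP(\Delta)+O(1/p) \]
as the residue characteristic $p$ of the prime ${\mathfrak p}$ tends to infinity.

{\rm (b)} One has $\GNP(\Sigma,p)=\HP(\Delta)+O(1/p)$.
\end{corollary}

\begin{proof}
A generic $f\in{\mathbb C}^\Sigma$ is nondegenerate \cite{Ko}.  The pairs $(f,x)$ with $df(x)=0$ form a vector bundle over $X$ whose total space has dimension $|\Sigma|$.  By generic smoothness, a generic $f$ has $N$ simple critical points $x^{(1)},\dots,x^{(N)}$, and these are locally analytic functions of $f$.  The critical value $c_i=f(x^{(i)})$ satisfies $\partial c_i/\partial\lambda_u=(x^{(i)})^u$.  Our hypothesis makes the map $x\mapsto(x^u)_{u\in\Sigma}$ injective on $X$, so $c_i-c_j$ is nonconstant for $i\neq j$.  The hypotheses of Theorem~\ref{main} define a constructible subset of ${\mathbb A}^\Sigma_{\mathbb Z}$.  They therefore hold on a dense open set ${\mathcal U}$ defined over ${\mathbb Q}$, and they hold for almost all reductions of any $f\in{\mathcal U}(\overline{\mathbb Q})$.  This proves (a), and (b) follows from (a) and \eqref{ASbound}.
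\end{proof}

{\bf Remark.}  In \cite{W2} all sums are taken over the torus.  In case (A) this makes no difference.  If $f_J$ denotes the restriction of $f$ to the coordinate subspace ${\mathbb A}^J$, then
\[ L({\mathbb G}_m^n,f,T)^{(-1)^{n-1}}=\prod_{J\subseteq\{1,\dots,n\}}L({\mathbb A}^J,f_J,T)^{(-1)^{|J|-1}}. \]
The expressions \eqref{poincare} for the $f_J$ add up to $(1-t)^n\sum_{u\in M}t^{w(u)}$, which defines the toric Hodge polygon.  Applying Corollary~\ref{wan} to each $f_J$ thus gives its analogue for sums over ${\mathbb G}_m^n$.

\section{The Gauss--Manin connection}

In this section we collect the data that do not depend on $p$.  Let $R$ be an integral domain of characteristic zero, finitely generated over ${\mathbb Z}$ and containing $1/D$.  Let $f$ have coefficients in $R$ and be nondegenerate over its fraction field.  We shall invert finitely many nonzero elements of $R$ without changing notation.

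The module $\Omega^i$ of $i$-forms on $X$ over $R$ is free on the monomial forms $x^u\,dx_I/x_I$, where $|I|=i$, $u\in M$, and in case (A) $u_j\geq1$ for $j\in I$.  We give such a form the weight $w(u)$.  Then $d$ preserves weights and $df\wedge$ raises them by at most $1$.  Let $\partial$ be the part of $df\wedge$ that raises weights by exactly $1$.  By Kouchnirenko's theorem (\cite{Ko}, \cite[Section~2]{AS}), over the fraction field of $R$ the cohomology of $(\Omega^\bullet,\partial)$ is finite-dimensional and is concentrated in degree $n$.  (In case (A) this follows, by taking iterated residues, from the statement for logarithmic forms on the coordinate subspaces.)  The left-hand side of \eqref{poincare} is the graded Euler characteristic of this complex.  Its cohomology therefore has a basis of monomial $n$-forms $\omega_1,\dots,\omega_N$ of weights $w_1,\dots,w_N$.

The $\Omega^i$ are finitely generated modules over the graded ring associated to $R[M]$ by the weight filtration, which is Noetherian.  After localizing $R$ we may thus assume:
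\begin{equation}\label{koszul}
\text{$H^i(\Omega^\bullet,\partial)=0$ for $i<n$, and $H^n(\Omega^\bullet,\partial)$ is free over $R$ on $\omega_1,\dots,\omega_N$.}
\end{equation}
This property is preserved by every base change.

\begin{lemma}\label{reduction}
The module $\Omega^n[z^{-1}]/(z^{-1}d+df\wedge)\Omega^{n-1}[z^{-1}]$ is free over $R[z^{-1}]$ on $\omega_1,\dots,\omega_N$.  Let $\rho_z(\eta)$ be the coordinate vector of $\eta\in\Omega^n$.  If all terms of $\eta$ have weight $\leq\nu$, then the $i$-th entry of $\rho_z(\eta)$ is an $R$-linear combination of the $z^{-l}$ with $0\leq l\leq\nu-w_i$.
\end{lemma}

\begin{proof}
By \eqref{koszul} and induction on the weight, the complex $(\Omega^\bullet,df\wedge)$ also satisfies \eqref{koszul}, and one can write $\eta=\sum_{w_i\leq\nu}g_i\omega_i+df\wedge\eta_1$ with $g_i\in R$ and $\eta_1$ of weight $\leq\nu-1$.  In the quotient, $df\wedge\eta_1=-z^{-1}d\eta_1$.  Induction on $\nu$ shows that the $\omega_i$ span, with the stated bound on $l$.

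Suppose that $\sum_ig_i\omega_i=(z^{-1}d+df\wedge)\xi$ with $g_i\in R[z^{-1}]$.  Reducing modulo $z^{-1}$, we find that the $g_i$ have no constant term and that the constant term of $\xi$ is of the form $df\wedge\xi'$.  We may subtract $(z^{-1}d+df\wedge)\xi'$ from $\xi$, multiply the relation by $z$, and repeat.  Hence all $g_i$ vanish.
\end{proof}

After inverting $z$, the operator $\nabla=z\,\partial/\partial z+zf$ acts on this module.  In the basis $\{\omega_i\}$ we have $\nabla=z\,d/dz+A(z)$, where by Lemma~\ref{reduction}
\begin{equation}\label{Amatrix}
A_{ij}(z)=\sum_{0\leq l\leq w_j+1-w_i}a_{ijl}\,z^{1-l},\qquad a_{ijl}\in R.
\end{equation}
Put $W=\diag(w_1,\dots,w_N)$.  In the basis $\{z^{w_i}\omega_i\}$ the connection matrix is
\[ B(z)=W+z^{-W}A(z)z^{W}, \]
and \eqref{Amatrix} shows that its entries lie in $R[z^{1/D}]$.

Call $k\in\{1,\dots,N-1\}$ a {\it break\/} if $w_k<w_{k+1}$.  Fix a break $k$ and put $S=\{1,\dots,k\}$.  The $k$-th exterior power of our module has the basis $\omega_J=\bigwedge_{j\in J}\omega_j$, $|J|=k$.  Writing $w_J=\sum_{j\in J}w_j$, we have
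\begin{equation}\label{gap}
w_J\geq w_S+1/D\quad\text{for $J\neq S$.}
\end{equation}
Let $B^{[k]}$ denote the action of $B$ on the $k$-th exterior power as a derivation, and let $e_S$ be the standard basis vector indexed by $S$.  Define vectors with entries in $R[z^{1/D}]$ by
\[ \xi_m=\big(z\,d/dz+B^{[k]}\big)^me_S,\qquad m\geq0. \]
Let $r$ be the least integer for which $\xi_0,\dots,\xi_r$ are linearly dependent over $R[z^{1/D}]$.  Choose a nonzero $r\times r$ minor of the matrix $(\xi_0,\dots,\xi_{r-1})$, say
\begin{equation}\label{delta}
\delta(z)=\delta_0z^{\gamma}+\text{higher powers of $z^{1/D}$},\qquad\delta_0\neq0.
\end{equation}
We invert $\delta_0$ in $R$.  Then under every homomorphism from $R$ to a field, $\xi_0,\dots,\xi_{r-1}$ remain a basis for the span of all the $\xi_m$.  We make these choices for each break.

\section{The Frobenius matrix}

Let $K$ be the unramified extension of ${\mathbb Q}_p$ with residue field ${\mathbb F}_q$, let $\cO$ be its ring of integers, and let $\sigma$ be its Frobenius automorphism.  Fix a homomorphism $R\to\cO$ and use it to regard the objects of Section~3 as defined over $\cO$.  Until the end of Proposition~\ref{order} we assume that the reduction $\bar f$ of $f$ satisfies the hypotheses of Theorem~\ref{main}.  Put $\varepsilon=(2p-1)/(p^2(p-1))$.  We also assume that $p$ is odd and so large that
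\begin{equation}\label{large}
\varepsilon(1+w_N)<\frac1{2p}\quad\text{and}\quad\frac{\gamma}{p-1}<\frac1{2D}\ \text{ for every break.}
\end{equation}
Choose $\pi$ with $\pi^{p-1}=-p$ and a root $\pi^{1/D}$, and extend $\sigma$ so that it fixes $\pi^{1/D}$.  Put
\[ \hat z=-z^p/p, \]
so that $\hat z=\pi$ when $z=\pi$.

For $c\in\cO$ let
\[ \theta_c(z)=\exp(cz-c^\sigma\hat z)=\exp\Big(cz+\frac{(cz)^p}{p}\Big)\exp\Big(\frac{c^\sigma-c^p}{p}\,z^p\Big). \]
By Dwork \cite{D1}, the coefficient of $t^m$ in $\exp(\pi(t-t^p))$ has valuation $\geq m(p-1)/p^2$.  It follows that the coefficient of $z^m$ in the first factor has valuation $\geq-\varepsilon m$.  The same is true of the second factor, since $\ord j!\leq j/(p-1)$.  Thus $\theta_c$ and its inverse $\theta_{-c}$ converge for $\ord z>\varepsilon$.  Furthermore,
\[ E(z,x):=\exp\big(zf(x)-\hat zf^\sigma(x^p)\big)=\prod_u\theta_{\lambda_u}(zx^u)=\sum_{m=0}^\infty E_m(x)z^m, \]
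where $E_m$ has weight $\leq m$ and its coefficients lie in $K$ and have valuation $\geq-\varepsilon m$.

Let $\psi$ send $x^u\,dx_I/x_I$ to $x^{u/p}\,dx_I/x_I$ if $p$ divides $u$ and to $0$ otherwise.  For an $i$-form $\eta$ put $\alpha(\eta)=p^{n-i}\psi(E\eta)$.  Formally $\alpha=p^{n-i}e^{-\hat zf^\sigma}\circ\psi\circ e^{zf}$, so
\begin{equation}\label{commute}
\begin{aligned}
\alpha\circ(d+z\,df\wedge)&=(d+\hat z\,df^\sigma\wedge)\circ\alpha,\\
\alpha\circ(z\,\partial/\partial z+zf)&=(z\,\partial/\partial z+p\hat zf^\sigma)\circ\alpha.
\end{aligned}
\end{equation}
Let $\rho^\sigma$ be the map of Lemma~\ref{reduction} for $f^\sigma$.  We define $\Phi(z)$ to be the matrix whose $j$-th column is
\begin{equation}\label{column}
\sum_{m=0}^\infty z^m\rho^\sigma_{\hat z}\big(\psi(E_m\omega_j)\big).
\end{equation}

\begin{proposition}\label{frob}
The series \eqref{column} converges for $\varepsilon<\ord z<\infty$, and
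\begin{equation}\label{expansion}
\Phi_{ij}(z)=\sum_{e\geq pw_i-w_j}\phi_{ije}z^e,\qquad\phi_{ije}\in K,\quad\ord\phi_{ije}\geq-\varepsilon e.
\end{equation}
Moreover,
\begin{equation}\label{horizontal}
z\Phi'(z)=\Phi(z)A(z)-pA^\sigma(\hat z)\Phi(z)
\end{equation}
and
\begin{equation}\label{trace}
L(X,\bar f,T)^{(-1)^{n-1}}=\det\big(1-T\,\Phi^{\sigma^{a-1}}(\pi)\cdots\Phi^\sigma(\pi)\Phi(\pi)\big).
\end{equation}
\end{proposition}

\begin{proof}
The form $\psi(E_m\omega_j)$ has weight $\leq(m+w_j)/p$.  By Lemma~\ref{reduction}, $\Phi_{ij}$ is a sum of terms
\[ \kappa_{ml}\,z^m\hat z^{-l}=\kappa_{ml}(-p)^lz^{m-pl},\qquad 0\leq l\leq\frac{m+w_j}{p}-w_i, \]
with $\kappa_{ml}\in K$ and $\ord\kappa_{ml}\geq-\varepsilon m$.  Since $\varepsilon<1/p$, these terms tend to zero uniformly on closed annuli in $\varepsilon<\ord z<\infty$.  If $e=m-pl$, then $e\geq pw_i-w_j$ and $\ord(\kappa_{ml}p^l)\geq l(1-\varepsilon p)-\varepsilon e$.  This gives \eqref{expansion}.  The same estimate allows us to apply $\rho^\sigma_{\hat z}$ term by term to the identities \eqref{commute}.  The first of them shows that $\rho^\sigma_{\hat z}(\alpha(\eta))=\Phi\rho_z(\eta)$ for all $\eta\in\Omega^n$, and the second then gives \eqref{horizontal}.

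Equation \eqref{trace} is Dwork's trace formula, and we recall the argument.  Set $z=\pi$.  The elements $\pi^{w(u)}x^u\,dx_I/x_I$ span over $\cO[\pi^{1/D}]$ a complex with differential $d+\pi\,df\wedge$.  When it is filtered by weight minus degree, the associated graded complex is a base change of $(\Omega^\bullet,\partial)$.  By \eqref{koszul} its cohomology is free on the $\pi^{w_i}\omega_i$.  A bounded complex of free modules with free cohomology is homotopy equivalent to its cohomology, so this remains true after $p$-adic completion.  The estimate for $E_m$ shows that $\alpha$ is completely continuous on the resulting Banach spaces.

Write $\exp(\pi f(x)-\pi f(x^q))=\sum_uF_ux^u$.  The alternating sum of the traces of $\alpha^{\sigma^{a-1}}\circ\dots\circ\alpha$ is
\[ \sum_{u\in M}F_{(q-1)u}(q-1)^{n-\zeta(u)}q^{\zeta(u)}, \]
which is the sum of the values of $\sum_uF_ux^u$ at the Teichm\"uller lifts of the points of $X({\mathbb F}_q)$.  For a suitable choice of $\chi$, these values are the numbers $\chi(\Tr\bar f(x))$.  Here the choice of the lift $f$ does not matter, since changing it multiplies the series by $g(x)/g(x^q)$ with $g$ convergent at these points.  The same reasoning applies over each extension of ${\mathbb F}_q$, and \eqref{trace} follows.
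\end{proof}

We now remove the Hodge weights from $\Phi$.  Put
\[ U(z)=z^{-pW}\Phi(z)z^W. \]
By \eqref{expansion}, the entries of $U$ lie in $K[[z^{1/D}]]$.  Equation \eqref{horizontal} becomes
\begin{equation}\label{Ueq}
zU'=UB-\tilde BU,
\end{equation}
where
\begin{equation}\label{Btilde}
\tilde B_{ij}=pW_{ij}-\sum_{0\leq l\leq w_j+1-w_i}a^\sigma_{ijl}(-p)^lz^{p(w_j+1-w_i-l)}.
\end{equation}

\begin{lemma}\label{unit}
{\rm (a)} For $s\leq p$ the coefficient of $z^s$ in $U$ has entries in $\cO$.  The terms with $s>p$ have valuation $>1/2$ at $z=\pi$.

{\rm (b)} The matrix $U(0)$ lies in ${\rm GL}_N(\cO)$.

{\rm (c)} The matrix $B(0)$ is nilpotent.
\end{lemma}

\begin{proof}
By \eqref{expansion} the coefficient of $z^s$ has valuation $\geq-\varepsilon(s+pw_N)$.  For $s\leq p$ this exceeds $-1$ by \eqref{large}, and $K$ is unramified.  For $s>p$ it exceeds $-s/(2p)$, while $\ord\pi^s>s/p$.  This proves (a).  In particular, $U(\pi)$ is integral and is congruent to $U(0)$ modulo the maximal ideal.  By \eqref{trace} and the equality of endpoints in \eqref{ASbound}, we have $\ord\det\Phi(\pi)=\sum_iw_i$.  So $\det U(\pi)$ is a unit, which proves (b).

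By \eqref{Ueq}, $B(0)$ is conjugate to $\tilde B(0)$.  By \eqref{Btilde}, $\tilde B(0)$ is conjugate by a diagonal matrix to $pB^\sigma(0)$.  The $j$-th elementary symmetric function $\beta_j$ of the eigenvalues of $B(0)$ thus satisfies $\beta_j=p^j\beta_j^\sigma$, so $\beta_j=0$ for $j\geq1$.
\end{proof}

\section{Stationary phase}

We next describe $\Phi$ near $z=\infty$.  Since $\bar f$ has $N$ distinct critical values, its critical points are simple.  After enlarging ${\mathbb F}_q$, they lift to critical points of $f$ in $X(\cO)$, with critical values $c_1,\dots,c_N\in\cO$ that are distinct modulo $p$.  Since $p$ is odd, after a further enlargement we can complete squares to obtain formal coordinates $y_1,\dots,y_n$ over $\cO$ at the $i$-th critical point in which
\[ f=c_i-\tfrac12(y_1^2+\dots+y_n^2). \]
If an $n$-form has the expansion $\eta=\sum_mg_my^m\,dy_1\cdots dy_n$ in these coordinates, put
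\[ I_i(\eta)=\sum_{m\in{\mathbb N}^n}g_{2m}\prod_{j=1}^n\frac{(2m_j)!}{2^{m_j}m_j!}\,z^{-m_j}. \]
One checks on monomials in $y$ that $I_i$ annihilates the image of $z^{-1}d+df\wedge$ and that $I_i\circ\nabla=(z\,d/dz+c_iz-n/2)\circ I_i$.  Let $Z(z)$ be the matrix with entries $I_i(\omega_j)$ and let $\Gamma=\diag(c_1,\dots,c_N)$.  Then
\begin{equation}\label{Zeq}
zZ'=ZA-(\Gamma z-n/2)Z.
\end{equation}

\begin{lemma}\label{Zconv}
The matrix $Z$ converges and is invertible on the disk $\ord z<1/(p-1)$ about $\infty$.
\end{lemma}

\begin{proof}
Convergence holds because $(2m)!/m!$ is divisible by $m!$.  The matrix $Z(\infty)$ evaluates the basis $\{\omega_j\}$ of $\Omega^n/df\wedge\Omega^{n-1}$ at the $N$ critical points, so it is invertible.  By \eqref{Amatrix} and \eqref{Zeq}, $z(\det Z)'/\det Z$ is a polynomial in $z$.  It also lies in $z^{-1}K[[z^{-1}]]$, so it is zero and $\det Z$ is constant.
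\end{proof}

Note that $\ord\hat z<1/(p-1)$ if and only if $\ord z<1/(p-1)$.  Hence $Z(z)$, $Z^\sigma(\hat z)$, and $\Phi(z)$ all converge on the annulus
\begin{equation}\label{annulus}
\varepsilon<\ord z<1/(p-1).
\end{equation}

\begin{proposition}\label{diagonal}
There is a constant invertible diagonal matrix $h$ such that on the annulus \eqref{annulus}
\[ Z^\sigma(\hat z)\,\Phi(z)\,Z(z)^{-1}=z^{(p-1)n/2}\,h\,\diag\big(\theta_{c_1}(z),\dots,\theta_{c_N}(z)\big). \]
\end{proposition}

\begin{proof}
Write the $(i,j)$-entry of the left-hand side as $z^{(p-1)n/2}\theta_{c_i}(z)g(z)$, where $g=\sum_{m\in{\mathbb Z}}g_mz^m$ converges on the annulus.  Equations \eqref{horizontal} and \eqref{Zeq} give $g'=(c_j-c_i)g$, that is, $mg_m=(c_j-c_i)g_{m-1}$.  If $i=j$, then $g$ is constant.  If $i\neq j$, then $g_m=0$ for $m<0$ and $g=g_0\exp((c_j-c_i)z)$.  As $c_j-c_i$ is a unit, this series diverges on the annulus unless $g_0=0$.  Finally, $h$ is invertible because $\det\Phi\neq0$.
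\end{proof}

\section{A subconnection preserved by Frobenius}

Let $H$ be the vector space over $\Cp(z)$ with basis $\{\omega_i\}$ and connection $\nabla$.  We need the following duality theorem (Sabbah \cite[Sections 11 and 12]{S} in case (A), Douai and Sabbah \cite{DS} in case (T)): for a convenient nondegenerate $f$ over ${\mathbb C}$, the dual of the Gauss--Manin connection is isomorphic to its pullback under $\iota\colon z\mapsto-z$.  Since $\Cp$ and ${\mathbb C}$ are isomorphic fields, we have
\begin{equation}\label{duality}
H^\vee\cong\iota^*H.
\end{equation}

We use the standard facts of differential Galois theory \cite{PS}.  By \eqref{Zeq}, $Z^{-1}e^{-\Gamma z}$ is a fundamental solution matrix for $\nabla+n/2$.  Its entries lie in the purely transcendental extension of $\Cp((z^{-1}))$ generated by the $e^{c_iz}$.  Let $G\subseteq{\rm GL}_N(\Cp)$ be the differential Galois group relative to this matrix.  Adding $n/2$ to $\nabla$ affects neither subconnections nor endomorphisms.

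The group $G$ contains the exponential torus, which consists of the matrices $\diag(t(c_1),\dots,t(c_N))$, where $t$ runs over the characters of $\sum_i{\mathbb Z}c_i$.  So a $G$-stable subspace $V\subseteq\bigwedge^k\Cp^N$ is the direct sum of its intersections with the coordinate subspaces on which $c_J=\sum_{j\in J}c_j$ is constant.  The correspondence between subconnections $\cV\subseteq\bigwedge^kH$ and $G$-stable subspaces $V$ therefore takes the form
\begin{equation}\label{corr}
\big({\textstyle\bigwedge^k}Z\big)\big(\cV\otimes\Cp((z^{-1}))\big)=V\otimes\Cp((z^{-1})).
\end{equation}

\begin{lemma}\label{group}
The group $G$ is connected and reductive, and it has a maximal torus consisting of diagonal matrices.
\end{lemma}

\begin{proof}
The fixed field of the identity component of $G$ is a finite Galois extension of $\Cp(z)$.  It is unramified away from $0$ and $\infty$, where $\nabla$ has no singularities.  It is contained in $\Cp((z^{-1}))$, so it is also unramified at $\infty$ and is therefore trivial.  Thus $G$ is connected.

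Since the $c_i$ are distinct, the centralizer of the exponential torus is diagonal, and so is any maximal torus containing it.  For the same reason, a subconnection $H_1\subseteq H$ corresponds to a coordinate subspace of $\Cp^N$, indexed by a set $I$.  By \eqref{duality}, $\iota^*(H/H_1)^\vee$ is isomorphic to a subconnection of $H$.  Its exponential factors at $\infty$ are those of $H/H_1$, so it corresponds to the complement of $I$.  Hence $H_1$ is a direct summand.  So $G$ has a faithful semisimple representation and is reductive.
\end{proof}

Fix a break $k$, and from now on let $\cV\subseteq\bigwedge^kH$ be the subconnection generated by~$\omega_S$.

\begin{lemma}\label{rigid}
No subconnection of $\bigwedge^kH$ other than $\cV$ is isomorphic to $\cV$.
\end{lemma}

\begin{proof}
By Lemma~\ref{group}, $\bigwedge^kH$ is semisimple, so an isomorphism between two subconnections extends to a horizontal endomorphism.  It thus suffices to show that every horizontal endomorphism maps $\omega_S$ to a multiple of itself.

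Let $P(z)$ be the matrix of such an endomorphism in the basis $\{\omega_J\}$.  Its entries are rational functions without poles away from $0$ and $\infty$.  By \eqref{Zeq}, each entry $g$ of $(\bigwedge^kZ)P(\bigwedge^kZ)^{-1}$ satisfies $g'=cg$ for some constant $c$.  Since $g\in\Cp((z^{-1}))$, it is constant.  So $P$ has no pole at $\infty$.

The matrix $\tilde P$ with entries $z^{w_{J'}-w_J}P_{JJ'}$ satisfies $z\tilde P'=\tilde PB^{[k]}-B^{[k]}\tilde P$.  If $z^s\tilde P_s$ is its term of lowest order, then $s\tilde P_s=[\tilde P_s,B^{[k]}(0)]$, and Lemma~\ref{unit}(c) forces $s=0$.  By \eqref{gap}, $P_{JS}$ then vanishes at $0$ for $J\neq S$.  As it has no poles, it is zero.
\end{proof}

The proof of Theorem~\ref{main} rests on the following result.

\begin{theorem}\label{stable}
The vector $(\bigwedge^k\Phi)^{-1}\omega_S$ lies in $\cV\otimes\Cp((z))$.
\end{theorem}

\begin{proof}
Let $V$ correspond to $\cV$.  Since $\cV$ and $Z$ are defined over $K$, so is $V$, and we may apply $\sigma$ to \eqref{corr}.  Let $\cV^\sigma(\hat z)$ be the subspace obtained from $\cV^\sigma$ by substituting $\hat z$ for $z$.  It contains $\omega_S$.  Put
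\[ \cV_1=\big({\textstyle\bigwedge^k}\Phi\big)^{-1}\cV^\sigma(\hat z),\qquad V_1=\big({\textstyle\bigwedge^k}h\big)^{-1}V^\sigma. \]
Here $\cV_1$ is a subspace over the field of meromorphic functions on the disk $\ord z>\varepsilon$.  We must show that it is spanned by $\cV$.

The function $\prod_{j\in J}\theta_{c_j}=\theta_{c_J}$ depends only on $c_J$, and $V^\sigma$ is the direct sum of its intersections with the coordinate subspaces on which $c_J$ is constant.  Proposition~\ref{diagonal} therefore shows that on the annulus \eqref{annulus}, $\cV_1$ is spanned by $(\bigwedge^kZ)^{-1}V_1$.  By Lemma~\ref{Zconv} the latter is defined on the whole disk $\ord z<1/(p-1)$ about $\infty$.  The ratios of the Pl\"ucker coordinates of $\cV_1$ are thus meromorphic on the projective line over $\Cp$, hence rational.  So $\cV_1$ comes from a subspace of $\bigwedge^kH$, which we also denote by $\cV_1$.  It is a subconnection by \eqref{Zeq}, and by \eqref{corr} the corresponding $G$-stable subspace is $V_1$.

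Consider a diagonal maximal torus of $G$.  Its weight spaces in $\bigwedge^k\Cp^N$ are coordinate subspaces, so they are defined over ${\mathbb Q}$ and are preserved by $\bigwedge^kh$.  It follows that $V$ and $V_1$ have the same character on this torus.  Since $G$ is connected and reductive, they are isomorphic representations of $G$.  Hence $\cV_1\cong\cV$, and Lemma~\ref{rigid} gives $\cV_1=\cV$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $k$ be a break, and let $\mu(z)$ be the minor of $U(z)$ formed from the first $k$ rows and columns.

\begin{proposition}\label{order}
There is an $s\leq\gamma$ such that the coefficient of $z^s$ in $\mu$ is a unit.  If $s$ is the least such exponent, then
\[ a^{-1}\ord b_k=w_1+\dots+w_k+\frac{s}{p-1}. \]
\end{proposition}

\begin{proof}
By Lemma~\ref{unit}, $U$ defines an invertible matrix over the ring
\[ \Lambda={\mathbb F}_q[z^{1/D}]/(z^{\gamma+1/D}), \]
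on which $z\,d/dz$ acts.  Let $Y$ be the row of $\bigwedge^kU$ indexed by $S$, so that $Ye_S=\mu$.  By \eqref{large} we have $\gamma+1/D\leq p/D$.  So by \eqref{Btilde}, the image of $\tilde B_{ij}$ in $\Lambda$ is zero unless $w_i=w_j+1$.  Since $w_S$ is minimal, the row of $\tilde B^{[k]}$ indexed by $S$ vanishes over $\Lambda$.  Equation \eqref{Ueq} then gives $zY'=YB^{[k]}$ over $\Lambda$, and hence
\begin{equation}\label{derivs}
Y\xi_m=(z\,d/dz)^m\mu\quad\text{in $\Lambda$, for all $m\geq0$.}
\end{equation}

Put $\xi=(\bigwedge^kU)^{-1}e_S$, so that $Y\xi=1$.  Up to a power of $z$, this is the coordinate vector of $(\bigwedge^k\Phi)^{-1}\omega_S$ in the basis $\{z^{w_J}\omega_J\}$.  By Theorem~\ref{stable} it lies in the span of $\xi_0,\dots,\xi_{r-1}$.  Cramer's rule gives
\[ \delta\xi=\sum_{m=0}^{r-1}g_m\xi_m, \]
where each $g_m$ is a determinant formed from entries of $\xi,\xi_0,\dots,\xi_{r-1}$.  By Lemma~\ref{unit}, the $g_m$ are power series in $z^{1/D}$ whose coefficients up to order $p$ lie in $\cO$.  Applying $Y$ and using \eqref{derivs}, we obtain
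\[ \delta=\sum_{m=0}^{r-1}g_m\,(z\,d/dz)^m\mu\quad\text{in $\Lambda$.} \]
By \eqref{delta}, $\delta\neq0$ in $\Lambda$.  So $\mu\neq0$ in $\Lambda$, which is the first assertion.

Put $\nu=s/(p-1)$, so that $\nu<1/(2D)$ by \eqref{large}.  The coefficients of $\mu$ of order less than $s$ are divisible by $p$, so Lemma~\ref{unit}(a) gives $\ord\mu(\pi)=\nu$.  Let $Q$ be the matrix with entries
\[ Q_{JJ'}=\pi^{(p-1)(w_J-w_S)}\big({\textstyle\bigwedge^k}U(\pi)\big)_{JJ'}. \]
It is integral, $\ord Q_{SS}=\nu$, and by \eqref{gap} $\ord Q_{JJ'}\geq1/D$ for $J\neq S$.  Since $\Phi(\pi)=\pi^W\big(\pi^{(p-1)W}U(\pi)\big)\pi^{-W}$, Equation \eqref{trace} gives
\[ (-1)^kb_k=\pi^{a(p-1)w_S}\sum_{J_0,\dots,J_{a-1}}\ \prod_{i=0}^{a-1}Q^{\sigma^i}_{J_{i+1}J_i},\qquad J_a=J_0. \]
The term with all $J_i=S$ has valuation $a\nu$.  Consider a term in which $t\geq1$ of the sets $J_0,\dots,J_{a-1}$ differ from $S$.  It has $t$ factors of valuation $\geq1/D$ and at least $a-2t$ factors conjugate to $Q_{SS}$.  Its valuation is thus at least $(a-2t)\nu+t/D>a\nu$.  Therefore $\ord b_k=a(w_S+\nu)$.
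\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypotheses of the theorem define a constructible subset ${\mathcal S}$ of the affine space over ${\mathbb Z}$ with coordinates $\lambda_u$, $u\in\Delta\cap{\mathbb Z}^n$.  By Noetherian induction, it suffices to show that every integral locally closed subscheme ${\mathcal T}$ contained in ${\mathcal S}$ has a dense open subset whose points over finite fields satisfy \eqref{bound} for some constant $C$.  By \eqref{ASbound} and convexity one always has $\NP(f)-\HP(\Delta)\leq\sum_iw_i$.  So any finite set of characteristics can be accounted for by increasing $C$.

We may therefore assume that ${\mathcal T}$ dominates ${\rm Spec}\,{\mathbb Z}$ and, after shrinking it, that ${\mathcal T}={\rm Spec}\,R$ with $R$ smooth over ${\mathbb Z}$ and localized as in Section~3.  The numbers $\gamma$ are then fixed, and we may assume that $p$ is odd and satisfies \eqref{large}.  By smoothness, every point $R\to{\mathbb F}_q$ lifts to a homomorphism $R\to\cO$.  After enlarging ${\mathbb F}_q$ as in Section~5, Proposition~\ref{order} shows that
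\[ \NP(\bar f)\leq\HP(\Delta)+\frac{\max\gamma}{p-1} \]
at every break.  The two polygons agree at $0$ and $N$.  Since $\NP(\bar f)$ is convex and $\HP(\Delta)$ is linear between these points, the inequality holds on all of $[0,N]$.
\end{proof}

\section{Examples}

{\bf Example 1.}
Let $f$ be a polynomial of degree $d\geq2$ in $n$ variables over ${\mathbb F}_q$, with $p\nmid d$, whose leading form defines a smooth projective hypersurface.  By Bertini's theorem, a general linear change of variables over an extension of ${\mathbb F}_q$ makes $f$ nondegenerate for the simplex $\{u\in{\mathbb R}^n_{\geq0}\mid\sum_iu_i\leq d\}$.  Here $N=(d-1)^n$, and the $w_i$ are the numbers
\[ (u_1+\dots+u_n)/d,\qquad1\leq u_j\leq d-1. \]
If $f$ has $(d-1)^n$ distinct critical values, then by Theorem~\ref{main} the slopes of its Newton polygon differ from these numbers by $O(1/p)$, with a constant depending only on $n$ and $d$.

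Take $n=d=3$, so that $w_1=1$, $w_2=4/3$, and $\omega_1=dx_1dx_2dx_3$.  By \eqref{column}, $U_{11}(0)$ is congruent modulo $p$ to the coefficient of $(x_1x_2x_3)^{p-1}$ in $f^{p-1}/(p-1)!$.  Up to sign this is the Hasse invariant of the cubic curve defined by the leading form.  For large $p$, the first slope therefore equals $1$ exactly when this curve is ordinary.  If $f$ is defined over ${\mathbb Q}$, the curve is supersingular for infinitely many $p$ by a theorem of Elkies \cite{E}.  At these primes the Newton polygon of $f$ is not the generic one, but the first slope is still at most $1+C/p$.

{\bf Example 2.}
Let $m_1,\dots,m_n$ be positive integers and put
\[ f=x_1+\dots+x_n+\lambda x_1^{-m_1}\cdots x_n^{-m_n},\qquad\lambda\in{\mathbb F}_q^\times. \]
This is case (T), with $N=1+\sum_im_i$.  If $p>N$, then $f$ is nondegenerate and its critical values are the $N$ numbers $Ny$ with $y^N=\lambda\prod_im_i^{-m_i}$.  So \eqref{bound} holds for every $\lambda$, with no congruence condition on $p$.

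{\bf Example 3.}
It is not enough to assume that the critical points are simple.  The Dickson polynomial $x^5-5x^3+5x$ has four simple critical points but only the two critical values $\pm2$.  It permutes ${\mathbb F}_p$ when $p\equiv\pm2\pmod5$, and then $b_1=0$.  For these primes the Newton polygon is linear on $[0,2]$, so its value at $1$ is at least $3/10$, whereas that of the Hodge polygon is $1/5$.  This obstruction is studied by Ouyang and Yang \cite{OY}.

{\bf Example 4.}
Some hypothesis on the position of the origin is needed in Corollary~\ref{wan}(a).  Let $f=x_0g(x_1,x_2)$, where $g$ is a cubic polynomial over ${\mathbb Q}$ with sufficiently general coefficients.  The polytope of $f$ is not convenient, although its lattice points generate all the lattice points of its cone.  The slopes of its Hodge polygon are integers.  The sum of $\chi(\Tr f)$ over $({\mathbb F}_q^\times)^3$ equals
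\[ q\cdot\#\{x\in({\mathbb F}_q^\times)^2\mid g(x)=0\}-(q-1)^2. \]
So the Newton polygon has a side of slope $3/2$ whenever the curve $g=0$ is supersingular, and by \cite{E} this happens for infinitely many $p$.

\end{document}
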